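# The longitude survives: algebraic knots, cables of the figure-eight knot, and knot traces in topological concordance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the topological Akbulut–Kirby conjecture of Miller and Piccirillo: one 4-manifold is the 0-trace of infinitely many knots that are linearly independent in the topological concordance group. The same method proves Rudolph's conjecture that algebraic knots are linearly independent in concordance. It also shows that the (2,1)-cable of the figure-eight knot is not topologically slice, and that the Mazur pattern acts nontrivially on topological concordance.

## 1. Introduction

"Slice" and "concordant" refer to the topological locally flat category, and $\mathcal C$ is the corresponding concordance group. Independence in $\mathcal C$ implies independence in the smooth group. We write $E_K$, $G_K$ and $M_K$ for the exterior, group and 0-surgery of a knot $K$.

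**Knot traces.** Akbulut and Kirby conjectured that knots with the same 0-surgery are concordant. Yasui [Y] disproved this smoothly, and Miller and Piccirillo [MP] did so for knots with diffeomorphic 0-traces. They observed that all known topological concordance invariants are determined by the 0-surgery, and conjectured that the topological version holds up to reversal [MP, Conjecture 1.15]. They also asked whether infinitely many concordance classes can share a 0-trace. Kegel and Motegi [KM] recently found topologically non-concordant knots with the same $n$-trace for every $n\ne0$, leaving the case $n=0$.

**Theorem A.** *There are knots $K_0,K_1,K_2,\dots$ with diffeomorphic 0-traces that are linearly independent in $\mathcal C$. No two are concordant, even up to reversal.*

**Algebraic knots.** An algebraic knot is the link of an irreducible plane curve singularity. In 1976 Rudolph [R] asked whether these knots are independent in concordance. Lê [Lê] had shown that they are pairwise non-concordant, and Litherland [Li] proved independence for torus knots. Livingston and Melvin [LM] found relations in the algebraic concordance group. Hedden–Kirk–Livingston [HKL] and Conway–Kim–Politarczyk [CKP] proved independence for special families. Miyazaki [Miy] showed that no nontrivial combination is ribbon.

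**Theorem B.** *The nontrivial algebraic knots are linearly independent in $\mathcal C$.*

**Cables of the figure-eight knot.** Let $C_p$ be the $(p,1)$-cable of the figure-eight knot. These knots are rationally slice. Kawauchi asked in 1980 whether $C_2$ is slice. It is not ribbon [Miy] and not smoothly slice [DKMPS]. In the smooth group, the odd cables are independent [HKPS], and every $C_p$ with $p\ge2$ has infinite order [KPT]. To my knowledge, topological sliceness of $C_2$ was open, and no rationally slice knot was known to have infinite order in $\mathcal C$.

**Theorem C.** *The knots $C_p$, $p\geq2$, are linearly independent in $\mathcal C$. In particular, $C_2$ is not topologically slice.*

**Winding number one.** Miller and Piccirillo note that no winding number one pattern with slice underlying knot was known to act nontrivially on $\mathcal C$. The standard test case is the Mazur pattern $Q$. It acts nontrivially on smooth concordance [CFHH], but Casson–Gordon and metabelian invariants do not detect this [Ma].

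**Theorem D.** *If $J$ is not algebraically slice, then $J,Q(J),Q^2(J),\dots$ are pairwise distinct in $\mathcal C$.*

**Method.** Let $\pi$ be the group of a slice disc exterior, and let $H=[\pi,\pi]$. We work in quotients of $\pi/\gamma_3H$, where $\gamma_k$ denotes the lower central series. There are two new ingredients.

1. The longitude of a summand that is not algebraically slice has infinite order in $\gamma_2H/\gamma_3H$, for *every* slice disc. Two such longitudes are proportional only if the summands cancel algebraically (§3).
2. The $L^2$-signature defect detects the fractional Dehn twist along a torus precisely when the longitude of that torus survives (§2).

The vanishing theorem we use is due to Cochran–Orr–Teichner [COT], extended by Cha and Orr [CO, Cha]. The first ingredient combines Stallings' exact sequence [S] with Milnor duality [Mi]. The $\rho$-invariants of Dehn twists were studied in another setting in [CHH], and our use of the Cheeger–Gromov bound follows [CT].

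## 2. ρ-invariants and Dehn twists

### 2.1 Standard facts

Let $\rho(Y,\phi)$ be the Cheeger–Gromov invariant of a closed oriented 3-manifold $Y$ with a homomorphism $\phi:\pi_1Y\to\Gamma$. We use the following facts; see [CG, COT, Cha].

* **(ρ1)** $\rho(Y,\phi)$ depends only on $\ker\phi$. It vanishes for trivial $\phi$ and changes sign with the orientation.
* **(ρ2)** For a compact oriented 4-manifold $X$ over $\Gamma$, the sum of the $\rho$-invariants of its boundary components is $\operatorname{sign}^{(2)}_\Gamma X-\operatorname{sign}X$.
* **(ρ3)** If $Y'\to Y$ is an $m$-fold cover and $\pi_1Y'$ contains $\ker\phi$ and $\ker\psi$, then
$$\rho(Y',\phi)-\rho(Y',\psi)=m\big(\rho(Y,\phi)-\rho(Y,\psi)\big).$$
Indeed, the ordinary $\eta$-invariants cancel, and each $L^2$ $\eta$-invariant is an integral over a fundamental domain.
* **(ρ4)** For fixed $Y$, $|\rho(Y,\phi)|$ is bounded independently of $\Gamma$ and $\phi$.
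* **(ρ5)** Suppose that, for some prime $p$, the group $\Gamma$ has a finite subnormal series with abelian quotients having no torsion prime to $p$. If $\phi:\pi_1M_K\to\Gamma$ extends over a slice disc exterior, then $\rho(M_K,\phi)=0$ ([Cha, Theorem 1.2], [CO, Lemma 6.8]).

If $f$ is a self-adjoint element of the group ring of an abelian subgroup of $\Gamma$, then $\operatorname{sign}^{(2)}(f)$ is the Haar average of $\operatorname{sgn}\chi(f)$ over the characters $\chi$ of that subgroup.

A *system* on $Y$ is a homomorphism $\phi$ together with a nonzero $\alpha:\pi_1Y\to\mathbb Z$ such that $\ker\phi\subset\ker\alpha$. On $M_K$ we always take $\alpha$ to be the abelianization. Put
$$\delta(Y,\phi)=\rho(Y,\phi)-\rho(Y,\alpha).$$

### 2.2 Regluing along tori

Cut $Y$ into *pieces* along disjoint tori on which $\alpha\neq0$. For each such torus $T$, let $\lambda_T$ generate $\ker(\alpha|_{\pi_1T})$. Let $d_T\in\{1,2,\dots,\infty\}$ be the order of $\phi(\lambda_T)$.

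*Regluing with $k$ twists* along $T$ means performing $-1/k$ surgery on $\lambda_T$, relative to the framing given by $T$. This changes the gluing map by $k$ Dehn twists along $\lambda_T$. Let $Y'$ be obtained by regluing with $k_T$ twists along each $T$. Systems on $Y$ and $Y'$ *match* if $\alpha=\alpha'$ and $\ker\phi=\ker\phi'$ on the fundamental group of every piece.

**Proposition 2.1.** *Every system on $Y$ has a matching system on $Y'$. For any matching systems,*
$$\delta(Y',\phi')-\delta(Y,\phi)=\frac13\sum_Tk_T\,(1-d_T^{-2}).$$
*In particular, matching systems on the same manifold have the same $\delta$.*

*Proof.* A Dehn twist along $\lambda_T$ preserves $\alpha|_T$ and $\ker\phi|_T$. So the images under $\phi$ of the groups of the pieces and tori form a graph of groups for the new gluing, with injective edge maps. The natural map from $\pi_1Y'$ to its fundamental group gives a matching system, with $\alpha$ extended by zero on stable letters.

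Now take any matching systems. Form $X$ by joining $Y\times[0,1]$ to $Y'\times[2,3]$ with a copy of $P\times[1,2]$ for each piece $P$. Then
$$\partial X=Y'\sqcup-Y\sqcup\bigsqcup_T-N_{k_T},$$
where $N_k$ is $T^3$ reglued with $k$ twists. Thus $N_k$ is the boundary of the disc bundle $D_k$ of Euler number $k$ over the torus, and its circle fibre is $\lambda_T$.

Consider the graph of groups with two vertices $\operatorname{im}\phi$ and $\operatorname{im}\phi'$, and one edge $\phi(\pi_1P)\cong\phi'(\pi_1P)$ for each piece. Its vertex groups inject into its fundamental group. Hence both systems extend to a common system $(\Phi,\alpha)$ on $X$, without changing their kernels.

By excision, $H_*(X,Y)\cong\bigoplus_TH_{*-1}(T)$ with any local coefficients. A torus whose group has infinite image has vanishing $L^2$-Betti numbers. So the $L^2$-signatures of $X$ for $\Phi$ and for $\alpha$ both vanish, and (ρ2) gives
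$$\delta(Y',\phi')-\delta(Y,\phi)=\sum_T\delta(N_{k_T},\Phi).\tag{1}$$

The map $-\mathrm{id}$ of $N_0=T^3$ reverses orientation and preserves every subgroup of $\pi_1$. So $\delta(N_0,\Phi)=0$, which proves the last sentence of the proposition.

Apply that sentence to $N_k$ cut along $T$, noting that rescaling $\alpha$ does not affect $\delta$. It follows that $\delta(N_k,\Phi)$ depends only on $k$ and the order $d$ of the fibre. By (1) it is additive in $k$, so it equals $k\,c(d)$ for some number $c(d)$.

For finite $d$, choose $\chi:\pi_1N_d\to\mathbb Z/d$ sending the fibre to $1$. The associated cover is $N_1$. Apply (ρ3) to the identity homomorphism and to $\psi=(\alpha,\chi)$. This gives $c(\infty)=d^2(c(\infty)-c(d))$, that is,
$$c(d)=c(\infty)(1-d^{-2}).$$

It remains to compute $c(2)$. For $k>0$, the bundle $D_k$ has signature $1$ and is $L^2$-acyclic for $\alpha$, so $\rho(N_k,\alpha)=-1$. The deck involution of $N_1\to N_2$ extends over $D_1$. It has equivariant signature $1$, and its fixed surface has self-intersection $1$. The $G$-signature theorem therefore gives $\rho(N_2,\chi)=0$. Applying (ρ3) to $\psi$ and $\chi$ yields $2\rho(N_2,\psi)=\rho(N_1,\alpha)=-1$. Hence
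$$2c(2)=\delta(N_2,\psi)=-\tfrac12+1.$$
So $c(2)=1/4$ and $c(\infty)=1/3$. ∎

### 2.3 The twist formula

Suppose that $\alpha$ is onto and that every piece has one of two types:

1. a Seifert fibred space with $\alpha$ nonzero on the regular fibre;
2. a figure-eight knot exterior in whose group $\ker\phi$ is a characteristic subgroup.

Each piece determines a *vertical* slope on its boundary tori: the fibre in type 1, and the meridian in type 2.

Call one side of $T$ the inside. Choose a basis $(\mu_T,\lambda_T)$, oriented as a meridian and longitude would be if the inside were a knot exterior. The vertical slopes of the two sides are proportional to $\mu_T+a_{\rm in}\lambda_T$ and $\mu_T+a_{\rm out}\lambda_T$. Define the *twist*
$$\tau_T=a_{\rm in}-a_{\rm out}\in\mathbb Q.$$
It is independent of these choices and changes sign with the orientation of $Y$. Regluing with $k$ twists adds $k$ to it.

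**Proposition 2.2.** *In this situation, $\displaystyle\delta(Y,\phi)=\frac13\sum_T\tau_T(1-d_T^{-2})$.*

*Proof.* Pass to the $m$-fold cyclic cover $Y_m$ defined by $\alpha$, with $m$ sufficiently divisible. On a type 1 piece, $\alpha$ is a multiple of the class of a fibration over the circle with periodic monodromy. So each lift of that piece is $\Sigma\times S^1$, with $S^1$ vertical and $\ker\alpha=\pi_1\Sigma$.

If $|\alpha(\mu_T)|=w$, then $T$ has $w$ lifts, each with integer twist $m\tau_T/w$. Undo these twists, obtaining a manifold $Y^0$ with a matching system. By (ρ3) and Proposition 2.1,
$$m\,\delta(Y)=\delta(Y_m)=\delta(Y^0)+\frac m3\sum_T\tau_T(1-d_T^{-2}).$$

On each torus of $Y^0$, the two sides now have the same vertical class $v$. Every piece has an orientation-reversing diffeomorphism that negates $\alpha$, preserves $\ker\phi$, and acts on each boundary torus by $(v,\lambda)\mapsto(-v,\lambda)$. For $\Sigma\times S^1$, reflect the circle. For type 2, lift a positive amphichiral symmetry of the figure-eight knot.

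After an isotopy, these maps glue to an orientation-reversing diffeomorphism $r$ of $Y^0$. The system $(\phi\circ r_*,-\alpha\circ r_*)$ matches $(\phi,\alpha)$. Proposition 2.1 and (ρ1) give $\delta(Y^0)=-\delta(Y^0)$, so $\delta(Y^0)=0$. ∎

## 3. Longitudes in a slice disc exterior

Let $K$ be slice, with disc exterior $W$, so that $\partial W=M_K$. Put $\pi=\pi_1W$ and $H=[\pi,\pi]$. Tildes denote infinite cyclic covers, with deck transformation $t$. Set
$$V=H_1(\widetilde M_K;\mathbb Q),\qquad A=H_1(\widetilde W;\mathbb Q),\qquad Z=(\gamma_2H/\gamma_3H)\otimes\mathbb Q.$$
The spaces $V$ and $A$ are finite-dimensional [Mi]. Write $j$ for the map $V\to A$ and for its exterior square.

Stallings' five-term sequence, together with the surjection $H_2(\widetilde W)\to H_2(H)$, gives a $t$-equivariant exact sequence
$$H_2(\widetilde W;\mathbb Q)\longrightarrow\Lambda^2A\xrightarrow{\ b\ }Z\longrightarrow0,\qquad b(x\wedge y)=[x,y].$$

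**Lemma 3.1.** *If $r$ is $1$ or a prime power, then $t^r-1$ is invertible on $\ker b$. In particular, $b$ is injective on $t^r$-invariant elements.*

*Proof.* Let $r$ be a power of the prime $p$. Since $W$ is a homology circle, the Wang sequence shows that $t-1$ is invertible on $H_i(\widetilde W;\mathbb F_p)$ for $i>0$. So is $t^r-1=(t-1)^r$. Hence the $r$-fold cyclic cover of $W$ has $H_2=0$ over $\mathbb F_p$, and therefore over $\mathbb Q$.

By the Wang sequence again, $t^r-1$ is onto on $H_2(\widetilde W;\mathbb Q)$. It is thus onto on the finite-dimensional quotient $\ker b$, and so is invertible there. ∎

Let $x_i,y_i$ be standard generators of the group of a Seifert surface for $K$. The longitude is $\prod[x_i,y_i]$. The bivector $\sum x_i\wedge y_i\in\Lambda^2V$, viewed as a form on $V^*$, is the cup product evaluated on a lift of the capped surface. By Milnor duality [Mi], this form is nonsingular and $t$-invariant, and the image of $A^*$ is Lagrangian. Dually, $V$ has a $t$-invariant symplectic form for which
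$$L=\ker j\ \text{ is a $t$-invariant Lagrangian.}$$

For a symplectic subspace $U\subset V$ with symplectic basis $x_i,y_i$, put $\Omega(U)=\sum x_i\wedge y_i$. This does not depend on the basis. A connected sum decomposition of $K$ splits $V$ orthogonally into the rational Alexander modules $V_J$ of the summands. The longitude of a summand $J$ has class
$$[\lambda_J]=b\,j\,\Omega(V_J)\in Z.\tag{2}$$

We also use (2) for a companion $J$ of winding number $w$ in a fibred knot built by cabling and connected sum. In that case $V$ is the homology of the fibre with its intersection form. The fibre contains $w$ disjoint copies of the fibre of $J$, cyclically permuted by $t$. They give orthogonal symplectic subspaces $V_J,tV_J,\dots,t^{w-1}V_J$, and $[\lambda_J]$ is defined up to powers of $t$.

**Lemma 3.2.**

(a) *If a power of $t$ preserves a symplectic subspace $U\ne0$ and acts irreducibly on it, then $j|_U$ is injective, and so $j\Omega(U)\ne0$.*

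(b) *Let $U$ be the orthogonal sum of symplectic subspaces $U_i$. If $\sum c_i\,j\Omega(U_i)=0$ with every $c_i\neq0$, then $L\cap U$ is Lagrangian in $U$, and $\sum j\Omega(U_i)=0$.*

*Proof.* (a) The subspace $L\cap U$ is invariant and isotropic, hence zero.

(b) The bivector $\sum c_i\Omega(U_i)$ is a nonsingular form on $U^*$ that vanishes on the image of $A^*$. So $j|_U$ has rank at most $\frac12\dim U$. Its kernel $L\cap U$ is isotropic, and is therefore Lagrangian. A symplectic basis of $U$ with every $x_i\in L$ shows that $j\Omega(U)=0$. ∎

If a symplectic automorphism has an invariant Lagrangian, its characteristic polynomial is $gg^*$. Here $g^*$ is the monic polynomial whose roots are the inverses of those of $g$.

### Two families of quotients

In a nilpotent group, the torsion elements form a characteristic subgroup, and so do those of order prime to $p$.

* Let $S\subset Z$ be a $t$-invariant subspace. Divide $\pi$ by all elements of $\gamma_2H$ whose class lies in $S$, and then by the torsion in the image of $H$. Call the result $\Gamma_S$. An element of $\gamma_2H$ is trivial in $\Gamma_S$ if its class lies in $S$, and has infinite order otherwise.
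* Let $z\in\gamma_2H$ have a nonzero $t$-invariant class, so that $z$ is central in $\Gamma_0$. Let $d=p^k$ with $p$ prime and $k\ge0$. Divide $\Gamma_0$ by $z^d$, and then by the torsion prime to $p$ in the image of $H$. Call the result $\Gamma_{z,d}$. Here $z$ has order $d$, and elements of $\gamma_2H$ with class outside $\mathbb Q[z]$ have infinite order.

In both cases, $H\to A$ factors through the image of $H$. That image is nilpotent of class at most two, and its torsion is a $p$-group. A torsion-free nilpotent group has torsion-free upper central quotients, so (ρ5) applies to these groups. It also applies to $\mathbb Z$. Therefore
$$\delta(M_K,\phi)=0\quad\text{for the maps $\phi$ to $\Gamma_S$ and to $\Gamma_{z,d}$.}\tag{3}$$

Whenever Proposition 2.2 applies to $M_K$ and $\Gamma_S$, we obtain
$$\sum_{T:\ [\lambda_T]\notin S}\tau_T=0.\tag{4}$$

### The pieces of a sum of cables

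The 0-surgery on a connected sum is the union of the exteriors of the summands and a piece (planar surface)$\times S^1$, whose fibre is the meridian. The exterior of the $(p,q)$-cable of $J$ is the union of $E_J$ and a cable space. The fibre of the cable space is $q\mu_J+p\lambda_J$ on the inner torus and $pq\,\mu+\lambda$ on the outer torus. For $q\ne0$, the map $\alpha$ is nonzero on all these fibres. It follows that:

* the boundary of the exterior of a summand that is a $(p,q)$-cable or torus knot has twist $1/(pq)$;
* the companion torus of $C_p$ has twist $-p$.

These signs are reversed for negatives of summands.

## 4. Proof of Theorem B

A nontrivial algebraic knot $J$ is an iterated torus knot. Its cabling parameters $(p_1,q_1),\dots,(p_k,q_k)$ satisfy $p_i\ge2$, $q_1>p_1$ and $q_{i+1}>p_ip_{i+1}q_i$ [EN]. Put $w_i=p_{i+1}\cdots p_k$ and $n_i=w_ip_iq_i$. Then
$$\Delta_J(t)=\frac{t-1}{t^{w_0}-1}\prod_{i=1}^k\frac{t^{n_i}-1}{t^{w_iq_i}-1},$$
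and the exponents satisfy
$$1<w_0<w_1q_1<n_1<w_2q_2<\dots<n_k.\tag{5}$$
Write $n(J)=n_k=p_kq_k$, and let $\Phi_n$ be the $n$th cyclotomic polynomial. We need three consequences.

1. $\Phi_{n(J)}$ divides $\Delta_J$ exactly once.
2. If $J_l$ is the $l$th stage of $J$, with $l<k$, then every root of $\Delta_{J_l}(t^{w_l})$ has order at most $n_l<n(J)$.
3. If $J$ and $J'$ are algebraic and $\Delta_J\Delta_{J'}$ is a square, then $J=J'$.

The third is Lê's argument. If the two lists (5) differ, let $n$ be the largest number in exactly one of them. Then $\Phi_n$ has odd multiplicity in the product. If the lists agree, so do the cabling parameters.

Suppose that $K=\epsilon_1J^1\#\cdots\#\epsilon_sJ^s$ is slice. Here $s\ge1$, the $J^i$ are nontrivial algebraic knots, $\epsilon_i=\pm1$, and equal knots have equal signs. Order them so that $n=n(J^1)$ is maximal. Let $V_i$ and $\lambda_i$ be the module and longitude of the $i$th summand. Cut $M_K$ along the boundaries of the exteriors of all stages of all summands. Every piece has type 1.

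Let $e$ be the projection onto the $\Phi_n$-primary summand of $V$ or $A$, and write $e$ also for its exterior square. Distinct cyclotomic primary summands of $V$ are orthogonal. So $e\,j\Omega(U)=j\Omega(eU)$ for every $t$-invariant symplectic subspace $U$.

By consequence 1, $eV_1$ is irreducible. Lemma 3.2(a) gives
$$e\,j\Omega(V_1)\neq0.\tag{6}$$
By (2) and Lemma 3.1, $[\lambda_1]$ is nonzero, and it is $t$-invariant. Subtracting (4) for $S=\mathbb Q[\lambda_1]$ from (4) for $S=0$ gives
$$\sum_{T\in\mathcal T}\tau_T=0,\tag{7}$$
where $\mathcal T$ is the set of tori for which $[\lambda_T]$ is a nonzero multiple of $[\lambda_1]$. This set contains the outer torus of the first summand.

Let $T\in\mathcal T$, say $[\lambda_T]=c[\lambda_1]$. The torus $T$ bounds the exterior of a stage $J$ of some summand, with winding number $w$. Put $U=\bigoplus_{i<w}t^iV_J$. The characteristic polynomial of $t$ on $U$ is $\Delta_J(t^w)$.

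Summing translates of (2) gives $bj\Omega(U)=wc\,bj\Omega(V_1)$. Both bivectors are $t$-invariant, so Lemma 3.1 gives
$$j\Omega(U)=wc\,j\Omega(V_1).$$
By (6), $eU\ne0$, so $\Phi_n$ divides $\Delta_J(t^w)$. By consequence 2 and the maximality of $n$, the stage $J$ is an entire summand, say the $i$th.

If $i\ne1$, Lemma 3.2(b) provides a $t$-invariant Lagrangian in $V_1\oplus V_i$. Since all factors are cyclotomic, $\Delta_{J^1}\Delta_{J^i}$ is a square. By consequence 3, $J^i=J^1$, and hence $\epsilon_i=\epsilon_1$.

Thus every term of the nonempty sum (7) equals $\epsilon_1/n$. This is a contradiction. ∎

## 5. Proof of Theorem C

Suppose that a nontrivial combination $K=\#_q\,m_qC_q$ is slice. After changing sign if necessary, fix $p\geq2$ with $m_p>0$. Cut $M_K$ along the companion torus and the outer torus of every summand.

We first check the type 2 condition. The commutator subgroup $F$ of a figure-eight group is free of rank two. In a summand $\pm C_q$, the map $t^q$ acts on $H_1(F;\mathbb Q)$ with the irreducible characteristic polynomial $x^2-3x+1$. By Lemma 3.2(a), this space injects into $A$. So the kernel of the map from the figure-eight group to any $\Gamma_S$ lies between $\gamma_3F$ and $\gamma_2F$. Since $\gamma_2F/\gamma_3F$ is cyclic, that kernel is characteristic. Hence (4) applies.

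Let $S'\subset\Lambda^2A$ be spanned by all $t$-translates of the bivectors $j\Omega(V_J)$ belonging to tori in summands with $q\neq p$. Put $S=b(S')$. None of those tori contributes to (4).

Let $e$ be the projection of $A$ onto its primary part for $t^{2p}-3t^p+1$, and again write $e$ for its exterior square. The polynomials $t^{2q}-3t^q+1$ are pairwise coprime, because their roots have different absolute values. So $e(S')=0$.

**Claim.** *The companion torus $T$ of each $C_p$ summand has $[\lambda_T]\notin S$.*

Write $p=rm$, with $r$ a power of $2$ and $m$ odd. Let $V_J$ be the module of the figure-eight companion, and put $U=\bigoplus_{i<m}t^{ri}V_J$. The characteristic polynomial of $t^r$ on $U$ is $x^{2m}-3x^m+1$. Its value at $-1$ is $5$. A factorization $gg^*$ would have $g$ integral with constant term $\pm1$, making this value a square up to sign. So $U$ has no $t^r$-invariant Lagrangian.

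By Lemma 3.2(b), $\omega=j\Omega(U)$ is nonzero. It is fixed by $t^r$ and by $e$. If $[\lambda_T]\in S$, then $b(\omega)\in S$, so $\omega\in S'+\ker b$. Project to the $(t^r-1)$-primary part of $\Lambda^2A$. This projection fixes $\omega$, preserves $S'$, and kills $\ker b$ by Lemma 3.1. Thus $\omega\in S'$, and so $\omega=e\omega=0$. This contradiction proves the claim.

Each $C_p$ summand therefore contributes $-p$ or $-p+1/p$ to (4), according to whether its outer longitude lies in $S$. Both numbers are negative, and the other summands contribute zero. This contradicts (4). ∎

## 6. Null-homotopic surgery and the proof of Theorem D

Suppose that a knot $J'\subset S^3$ is obtained from $J$ by $\pm1$ surgery on a curve $u$ that is null-homotopic in $E_J$. In the trace of this surgery, a null-homotopy and the core of the handle form an immersed sphere. Let $f\in\mathbb ZG_J$ be its equivariant intersection number with itself. The augmentation $f(1)=\pm1$ is the surgery coefficient.

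Call a system *two-step* if $\phi(\ker\alpha)$ is nilpotent of class at most two.

**Lemma 6.1.** *Suppose that the image of $f$ in $\mathbb Z[t^{\pm1}]$ is $\pm1$. Then $J$ and $J'$ have isomorphic Alexander modules. For any knot $J''$, every two-step system $\phi'$ on $M_{J'\#J''}$ extends over the surgery trace. Its restriction $\phi$ to $M_{J\#J''}$ is two-step and satisfies*
$$\delta(M_{J'\#J''},\phi')-\delta(M_{J\#J''},\phi)=\operatorname{sign}^{(2)}\phi(f)-f(1).$$

*Proof.* Let $X$ be the trace of the surgery on $E_J$, so that $\pi_1X=G_J$. Over $\mathbb Z[t^{\pm1}]$, the map $H_2(X)\to H_2(X,E_{J'})$ is a map between free modules of rank one, given by $f=\pm1$. So the surjection $G_{J'}\to G_J$ induces an isomorphism of Alexander modules.

We have $H_2([G_J,G_J])=0$, because $H_2(\widetilde E_J)=0$. By Stallings' theorem [S], the map of commutator subgroups is an isomorphism modulo $\gamma_3$. The belt circle of the handle therefore lies in $\gamma_3[G_{J'},G_{J'}]$ and is killed by $\phi'$. So $\phi'$ extends, with the same image.

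Apart from classes coming from the boundary, the intersection form of the cobordism between the two 0-surgeries is the $1\times1$ matrix $(f)$. Apply (ρ2) to $\phi$ and to $\alpha$, and subtract. ∎

*Proof of Theorem D.* We use two standard properties of the Mazur pattern. One crossing change at its clasp turns it into the core of the solid torus. Together with the axis of the solid torus, it forms a two-bridge link of determinant $14$. (See [CFHH, PX].)

So $Q$ is obtained from the core by $\pm1$ surgery on a crossing circle $u$ that has linking number zero with both the core and the axis. The exterior of the core is $T^2\times I$, and $u$ is null-homotopic there. The associated element is a Laurent polynomial $f(\mu,\lambda)$, invariant under inverting both variables. It presents the first homology of the universal abelian cover of the link exterior, so it is the Alexander polynomial of the link.

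Both components are unknotted and their linking number is one. The Torres formula therefore gives $f(\mu,1)=f(1,\lambda)=f(1,1)=\pm1$. Hence $f-f(1,1)$ is divisible by $(\mu-1)(\lambda-1)$, and $f(-1,-1)\equiv f(1,1)\pmod4$. Since $|f(-1,-1)|=14/2$, we get $f(-1,-1)=-7f(1,1)$. Thus $f$ changes sign on the unit torus, and
$$s=\int_{S^1\times S^1}\operatorname{sgn}f\;-\;f(1,1)\neq0,$$
where the measure is normalized.

Suppose that $Q^a(J)$ and $Q^{a+k}(J)$ are concordant, with $k>0$. The knot $Q^a(J)$ is algebraically concordant to $J$, so we may rename it $J$. Satellite operations respect concordance, so $Q^n(J)\#{-J}$ is slice for every positive multiple $n$ of $k$.

Fix such an $n$ and a slice disc. Since $J$ is not algebraically slice, $V_{-J}$ has no $t$-invariant Lagrangian [Lev]. By (2), Lemma 3.2(b) and Lemma 3.1, the longitude of $-J$ has infinite order in $\Gamma_0$. So the group $\langle\mu,\lambda\rangle\cong\mathbb Z^2$ of the torus separating the two exteriors injects into $\Gamma_0$.

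Apply Lemma 6.1 $n$ times, each time in a collar of this torus. With (3), this gives a system $\phi_n$ such that
$$0=\delta(M_{J\#-J},\phi_n)+ns.$$
For large $n$ this contradicts (ρ4). ∎

## 7. Proof of Theorem A

### 7.1 Construction

Let $R$ be the right-handed trefoil. Its fibre surface $F$ is a Hopf band with one more band attached. Let $B\subset\operatorname{int}F$ be a narrower copy of the Hopf band, with boundary $c_1\cup c_2$. Then $\Pi=F\setminus\operatorname{int}B$ is a pair of pants, consisting of collars of $c_1$ and $c_2$ joined by a thin band.

Choose a small ball, with coordinates $(x,y,z)$, that meets $F$ only in a thin piece of this band along the line $\{x=0,\ z=1\}$. Put the base point in the ball. Let $\beta$ be a loop in the ball encircling the band.

**A loop.** Perform $(1/n,-1/n)$ surgery on $(c_1,c_2)$, relative to the framing from $B$. Twisting along $B$ identifies the result with $S^3$ and leaves $R$ unchanged. This gives an embedding $e_n:S^3\setminus\Pi\to S^3\setminus R$. It inserts $\pm n$ copies of the core of $B$ whenever a loop crosses $B$.

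Let $\theta$ be a loop in $S^3\setminus\Pi$ that crosses $B$ once. Then $e_n(\theta)=\theta c^n$, where $c$ is a suitably based and oriented push-off of the core. Loops in $S^3\setminus F$ are unchanged.

The group $\pi_1(S^3\setminus F)=[G_R,G_R]$ is free of rank two. Choose a loop $v$ in $S^3\setminus F$ that equals $\theta\beta^{-1}\theta^{-1}$ in $G_R$, and put
$$g=\theta\beta\theta^{-1}v\in\pi_1(S^3\setminus\Pi).$$
Then $e_n(g)=\theta[c^n,\beta]\theta^{-1}$.

The loops $c$ and $\beta$ form a basis of $H_1(S^3\setminus F)$, since their linking matrix with the cores of the two bands is triangular with diagonal entries $\pm1$. The longitude $\lambda$ generates $\gamma_2/\gamma_3$ of the free group and is central in $G_R$ modulo $\gamma_3$. Therefore
$$e_n(g)\equiv\lambda^{\pm n}\pmod{\gamma_3[G_R,G_R]}.\tag{8}$$

**A surgery curve.** Choose an embedded disc $D_0\subset S^3\setminus\Pi$ that meets the ball in the half-plane $\{z=0,\ y\le0\}$ and the strip $\{z=-1,\ |y|\le1\}$. Raise the strip to $\{z=h(x),\ |y|\le1\}$. Here $h=-1$ for large $|x|$, $h=2$ near $0$, and $h$ has exactly two zeros, both simple. The strip now arches over the band. Let $u\subset S^3\setminus\Pi$ be the boundary of the resulting immersed disc. It has two properties.

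First, lowering the strip is an isotopy of $u$ inside the ball, because the edges $y=\pm1$ miss the $x$-axis. So $u$ bounds an embedded disc disjoint from $c_1\cup c_2$.

Second, narrowing the arch until it lies in $y>0$ is a homotopy of $u$, within $S^3\setminus\Pi$, to the boundary of an embedded disc. It involves two crossing changes, one at each zero of $h$. They have opposite signs, and their group elements differ by $\beta$, whose orientation we choose accordingly.

The ribbon in $D_0$ joining the half-plane to the strip may follow any path, and a half twist in it reverses both signs. We choose it so that the two contributions are $+g$ and $-g\beta$. With framing $+1$, the element associated with $u$ is then
$$f=1+g+g^{-1}-g\beta-(g\beta)^{-1}.\tag{9}$$

**The knots.** Let $K_n$ be the image of $R$ after $+1$ surgery on $u$ and $(1/n,-1/n)$ surgery on $(c_1,c_2)$.

Do the surgery on $u$ first. By the first property, this leaves the framed Hopf link $c_1\cup c_2$ unchanged. The image of $\Pi$ presents $K_0$ as an oriented band sum of the boundary components of a Hopf band, with the band allowed to pass through $B$. This is a band presentation with induced framing zero in the sense of [AJOT], and $K_n$ is its $n$-fold annulus twist. Such twists preserve the diffeomorphism type of the 0-trace [AJOT, Theorem 2.8]. So all the $K_n$ have diffeomorphic 0-traces.

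Now do the surgeries in the other order. Then $K_n$ is obtained from $R$ by $+1$ surgery on the null-homotopic curve $e_n(u)$, with associated element $e_n(f)$. The image of this element in $\mathbb Z[t^{\pm1}]$ is $1$, so Lemma 6.1 applies.

### 7.2 Independence

Suppose that $K=\epsilon_1K_{n_1}\#\cdots\#\epsilon_kK_{n_k}$ is slice, with $n_i\ge0$ and $\epsilon_i=\pm1$. We allow any summand to be reversed, which affects nothing below. It suffices to show that some $i$ has $n_i=n_1$ and $\epsilon_i=-\epsilon_1$.

Each summand has the irreducible module $V_i\cong\mathbb Q[t]/(t^2-t+1)$. By Lemmas 3.2(a) and 3.1, $V_i$ injects into $A$, and the longitude $\lambda_i$ has nonzero class in $Z$.

If $[\lambda_i]$ and $[\lambda_l]$ are proportional and $i\neq l$, then Lemmas 3.1 and 3.2(b) give $[\lambda_i]=-[\lambda_l]$. Three nonzero classes cannot be pairwise opposite. So
$$I=\{i:[\lambda_i]\in\mathbb Q[\lambda_1]\}$$
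has at most two elements.

Let $d$ be $1$ or a prime power, and map to $\Gamma_{\lambda_1,d}$. The order $d_i$ of $\lambda_i$ is $d$ for $i\in I$, and is infinite otherwise. Use Lemma 6.1 to replace each summand by a trefoil.

In the $i$th summand, (8) shows that $g$ maps to the central element $\lambda_i^{\pm n_i}$. Let $m_i$ be its order. The element $\beta$ has nonzero image in $A$, so it has infinite order modulo $\lambda_i$. By (9), this replacement contributes $\epsilon_i\,s(m_i)$, where $s(m)$ is the average of
$$\operatorname{sgn}(1+2\operatorname{Re}\zeta-2\operatorname{Re}\xi)-1$$
over $\xi\in S^1$ and over the $m$th roots of unity $\zeta$. For $m=\infty$, the variable $\zeta$ ranges over $S^1$. Directly from this definition,
$$s(1)=0,\qquad s(2)=-\tfrac23,\qquad s(m)<0\quad\text{for all }m\ge2.$$

Proposition 2.2 evaluates $\delta$ for the remaining sum of trefoils, whose tori have twists $\epsilon_i/6$. So (3) becomes
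$$\sum_i\epsilon_i\Big(\frac{1-d_i^{-2}}{18}+s(m_i)\Big)=0.$$
The terms with $i\notin I$ do not depend on $d$, and those with $i\in I$ vanish at $d=1$. Hence, for every prime power $d$,
$$\sum_{i\in I}\epsilon_i\Big(\frac{1-d^{-2}}{18}+s\Big(\frac d{\gcd(d,n_i)}\Big)\Big)=0.\tag{10}$$

Taking $d=2$ gives $\frac1{24}\sum_{i\in I}\epsilon_i\in\frac23\mathbb Z$. Since $1\le|I|\le2$, it follows that $I=\{1,i\}$ with $\epsilon_i=-\epsilon_1$.

Equation (10) now says that $s(d/\gcd(d,n_1))=s(d/\gcd(d,n_i))$ for every prime power $d$. As $s$ vanishes only at $1$, the numbers $n_1$ and $n_i$ are divisible by the same prime powers. So $n_1=n_i$. ∎
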